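\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sxs}{S^{2}\times S^{2}}

\title{TWO STABILIZATIONS TRIVIALIZE THE DEHN TWIST ON $K3\#K3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lin showed that the Dehn twist along the neck of $K3\#K3$ remains smoothly nontrivial after one stabilization by $\sxs$. We prove that it becomes trivial after two, so exactly two are needed. More generally, on any closed simply connected spin 4-manifold, every homologically trivial product of Dehn twists along 2-spheres of square $\pm2$ is smoothly isotopic to the identity after two stabilizations. We deduce the same bound for the neck twist on $X\#X'$ whenever $X$ is a connected sum of complete intersections and simply connected elliptic surfaces. For a sum of two simply connected elliptic surfaces, the neck twist survives one stabilization exactly when both are homotopy $K3$ surfaces.
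\end{abstract}

\maketitle

\section{Introduction}

A self-diffeomorphism of a smooth 4-manifold is \emph{exotic} if it is isotopic to the identity topologically but not smoothly. The first examples are due to Ruberman \cite{Rub}. On a closed simply connected 4-manifold, the work of Kreck \cite{Kreck} and Quinn \cite{Quinn} (see also \cite{GGHKP}) shows that an exotic diffeomorphism becomes smoothly trivial after finitely many \emph{stabilizations}, that is, connected sums with the identity map of $\sxs$. The proof does not say how many. The following is known about this number.
\begin{itemize}
\item One stabilization suffices for many of the early examples \cite{AKMR,KMPW}.
\item Kronheimer-Mrowka \cite{KM} proved that the Dehn twist $\delta$ along the neck of $K3\#K3$ is exotic. Lin \cite{Lin} proved that it remains so after one stabilization.
\item Konno \cite{Konno} found many more exotic neck twists, including those on the sums of elliptic surfaces $E(8k+2)\#E(8l+2)$ for all $k,l\geq0$. He asked whether the latter survive a stabilization.
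\item Kang-Park-Taniguchi \cite{KPT} found an exotic diffeomorphism of a contractible 4-manifold with boundary that survives two stabilizations.
\end{itemize}
We know of no explicit upper bound for $\delta$ in the literature. This leaves a basic question.

\begin{ques}
How many stabilizations does it take to make $\delta$ smoothly isotopic to the identity?
\end{ques}

We answer it completely.

\begin{thm}[Main Theorem]\label{thm:main}
The Dehn twist along the neck of $K3\#K3$ is smoothly isotopic to the identity after $n$ stabilizations if and only if $n\geq2$.
\end{thm}

The ``only if'' part is Lin's theorem, and the new part is the isotopy. As far as we know, this is the first exotic diffeomorphism for which the number of stabilizations is known exactly and exceeds one.

The upper bound is a case of a general statement about another kind of Dehn twist. An embedded 2-sphere $S$ of square $\pm2$ determines a diffeomorphism $\tau_S$ that acts on homology as a reflection. A homologically trivial product of such twists can be exotic, and Konno-Lin-Mukherjee-Mu\~noz-Ech\'aniz \cite{KLMME2} asked when a product of twists is smoothly trivial. In the spin case, homology is the only obstruction after two stabilizations.

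\begin{thm}\label{thm:products}
Let $X$ be a closed simply connected spin 4-manifold, and let $S_1,\dots,S_r\subset X$ be embedded 2-spheres of square $\pm2$. If $\tau_{S_1}\cdots\tau_{S_r}$ acts trivially on $H_2(X;\Z)$, then it is smoothly isotopic to the identity after two stabilizations. The isotopy can be taken relative to a ball disjoint from the spheres.
\end{thm}

The number two is optimal, because $\delta$ is such a product (Lemma \ref{lem:pencil}). Theorem \ref{thm:products} also controls many other neck twists.

\begin{thm}\label{thm:sums}
Let $X$ be a connected sum of closed simply connected 4-manifolds, each of which is, up to orientation, an elliptic surface or a smooth hyperplane section of a smooth projective threefold (for example, a complete intersection). Then the boundary Dehn twist of the punctured $X$ is smoothly trivial relative to the boundary after two stabilizations. Hence so is the neck twist on $X\#X'$, for every oriented 4-manifold $X'$.
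\end{thm}

\begin{thm}\label{thm:elliptic}
Let $X$ and $X'$ be simply connected elliptic surfaces. The neck twist on $X\#X'$ remains smoothly nontrivial after one stabilization if and only if $X$ and $X'$ are both homotopy $K3$ surfaces.
\end{thm}

So the answer to Konno's question is negative unless $k=l=0$. Together with his theorem, this shows that the neck twist on $E(8k+2)\#E(8l+2)$ needs exactly one stabilization when $(k,l)\neq(0,0)$.

Here is an outline of the proof. Let $X_n=X\#n(\sxs)$ and $\Lambda=H_2(X_1;\Z)$. By a theorem of Wall, every class $v\in\Lambda$ of square $\pm2$ is represented by a sphere in $X_1$. This is the role of the first stabilization. Using Gabai's light bulb theorem, we show that after the second stabilization the twist along this sphere depends only on $\pm v$. The twists then generate a central extension of the orthogonal group $O(\Lambda)$. An arithmetic argument shows that the extension has trivial kernel, which gives Theorem \ref{thm:products}. Finally, a Lefschetz pencil expresses the twist along a 3-sphere as a product of twists along 2-spheres.

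Several ideas are borrowed. The use of the light bulb theorem after a stabilization comes from Auckly-Kim-Melvin-Ruberman-Schwartz \cite{AKMRS}. The arithmetic argument follows the pattern of the classical proofs of centrality and stability for $K_2$ (see \cite{Milnor} for the former). For elliptic surfaces $E(n)$, the boundary twist was identified with the boundary twist of a Milnor fiber in \cite{KLMME1}. Commutator expressions for boundary twists, which we use in Section \ref{sec:second}, appear in \cite{BK,YLin,Lindblad}. Sections over orthogonal groups built from light bulb systems are the subject of a recent preprint of Liu \cite{Liu}. We have not compared his statements with ours, and there may be overlap with Sections \ref{sec:key} and \ref{sec:lifts}.

We have not been able to decide whether Theorem \ref{thm:sums} holds for \emph{every} closed simply connected $X$. Its conclusion depends only on the diffeomorphism type of $X_2$. So a counterexample would either violate the $\frac{11}{8}$-conjecture or give two homeomorphic closed simply connected 4-manifolds that remain nondiffeomorphic after two stabilizations.

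Section 2 fixes notation and states the results that we quote. Section 3 contains the proofs. Its last subsection gives a shorter second proof of Theorem \ref{thm:main}, which does not use the key proposition.

\section{Background Material}

\subsection{Background on Dehn Twists and Stabilization}

Manifolds are smooth and oriented, diffeomorphisms preserve orientation, and homology has integer coefficients. Let $X$ be a closed simply connected 4-manifold, and let $X^\circ$ be the complement of an open ball. We write $\Gamma(X)$ for the group of isotopy classes of diffeomorphisms of $X^\circ$ that are the identity near the boundary. Diffeomorphisms of submanifolds are extended by the identity. In particular, regarding $X_1^\circ$ as the boundary connected sum of $X^\circ$ and $(\sxs)^\circ$ gives the stabilization homomorphism
\[
\Gamma(X)\to\Gamma(X_1),\qquad \varphi\mapsto\varphi^+ .
\]

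The Dehn twist along a 3-sphere is given on a collar $S^3\times[0,1]$ by $(x,s)\mapsto(\gamma(s)x,s)$, where $\gamma$ is an essential loop in $SO(4)$. Let $\delta_X\in\Gamma(X)$ be the twist along a sphere parallel to $\partial X^\circ$. The neck twist on $X\#X'$ is the extension of $\delta_X$.

\begin{fact}[See \cite{Gia,KM,OP}]\label{fact:delta}\leavevmode
\begin{enumerate}
\item The class $\delta_X$ is central and generates the kernel of the surjection $\Gamma(X)\to\pi_0\mathrm{Diff}(X)$. It is trivial if $X$ is not spin.
\item Suppose $k$ is the identity on a ball $B$ in the interior of $X^\circ$ and is trivial in $\Gamma(X)$. Then, relative to $B\cup\partial X^\circ$, it is isotopic to the identity or to the twist along $\partial B$.
\item We have $\delta_{X\#X'}=\delta_X\delta_{X'}$ and $\delta_{\sxs}=1$. In particular $\delta_X^+=\delta_{X_1}$.
\end{enumerate}
\end{fact}

The first two items come from the action of the diffeomorphism group on the frame bundle, whose fundamental group is $\Z/2$ in the spin case and trivial otherwise. The third comes from circle actions on $S^4$ and $\sxs$ that fix a 2-sphere. By (3), it does not matter on which side of a neck we stabilize.

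\begin{fact}[See \cite{Seidel}]\label{fact:tau}
An embedded 2-sphere $S\subset X^\circ$ of square $\pm2$ determines a Dehn twist $\tau_S\in\Gamma(X)$, supported near $S$. It depends only on the isotopy class of the unoriented sphere, and it acts on $H_2(X)$ as the reflection in $[S]$. Moreover, $\tau_S^2=1$ and $\varphi\tau_S\varphi^{-1}=\tau_{\varphi(S)}$.
\end{fact}

A \emph{dual} of an embedded sphere is an embedded sphere of square zero that meets it transversely in one point.

\begin{fact}[{Gabai \cite[Theorem 1.2]{Gabai}}]\label{fact:gabai}
In a simply connected 4-manifold, two homologous embedded spheres with a common dual are ambiently isotopic. If they coincide near the dual, the isotopy can be chosen to fix a neighborhood of the dual pointwise.
\end{fact}

\begin{fact}[\cite{AKMRS}]\label{fact:akmrs}
Two homologous, non-characteristic embedded spheres in $X$ with simply connected complements are isotopic in $X_1$.
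\end{fact}

An isotopy of a surface generically misses a point, so the last isotopy may be taken inside $X_1^\circ$.

\begin{fact}[Wall \cite{Wall}]\label{fact:wall}
If the intersection form of $X$ is indefinite, then every isometry of $H_2(X_1)$ is induced by an element of $\Gamma(X_1)$.
\end{fact}

\subsection{Background on Integral Orthogonal Groups}

Let $U$ be the hyperbolic plane. Its copies $U_i$ have bases $e_i,f_i$ with $e_i^2=f_i^2=0$ and $e_i\cdot f_i=1$. Let $\Lambda$ be an even unimodular lattice. A \emph{root} is a vector $v$ with $v^2=\pm2$, and $r_v$ is the reflection in $v$. For a primitive isotropic $u\in\Lambda$ and $x\in u^\perp$, the \emph{Eichler transvection} is
\[
T(u,x)z=z+(z\cdot u)x-(z\cdot x)u-\tfrac12x^2(z\cdot u)u .
\]
The map $x\mapsto T(u,x)$ is an isomorphism from $u^\perp/\Z u$ onto the group $\cT_u$ of isometries that fix $u$ and act trivially on $u^\perp/\Z u$. For $g\in O(\Lambda)$ and a root $y\in u^\perp$, we have
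\begin{equation}\label{eq:transvection}
gT(u,x)g^{-1}=T(gu,gx),\qquad r_yr_{y+u}=T(u,\pm y).
\end{equation}

For a nondegenerate primitive sublattice $M\subset\Lambda$, let $G(M)\subset O(\Lambda)$ be the subgroup that fixes $M^\perp$ pointwise. Restriction identifies it with the group of isometries of $M$ that act trivially on $M^*/M$.

\begin{fact}[{Eichler; see \cite[Proposition 3.3]{GHS}}]\label{fact:eichler}
Suppose $M\supset U_1\oplus U_2$. The group generated by the $T(e_1,x)$ and $T(f_1,x)$ with $x\in M\cap U_1^\perp$ acts transitively on the vectors $v\in M$ of any given square that satisfy $v\cdot M=\Z$.
\end{fact}

\begin{fact}[{Kneser \cite{Kneser}; see \cite[Theorem 1.1 and Corollary 1.2]{GHS}}]\label{fact:kneser}
If $M\supset3U$, then $G(M)$ is generated by the reflections in the roots of $M$.
\end{fact}

The cited results treat the subgroup on which the determinant and the real spinor norm are trivial. The other three cosets contain $r_{e_1+f_1}$, $r_{e_1-f_1}$ and their product.

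\begin{fact}[{\cite[Corollary 10.3]{Milnor}}]\label{fact:milnor}
The group $SL_4(\Z)$ is presented by the elementary matrices $x_{ij}$ $(i\neq j)$, subject to the Steinberg relations
\[
[x_{ij},x_{jk}]=x_{ik}\quad(i\neq k),\qquad [x_{ij},x_{kl}]=1\quad(j\neq k,\ i\neq l),
\]
and the relation $(x_{12}x_{21}^{-1}x_{12})^4=1$.
\end{fact}

Let $\Delta(M)$ be the simplicial complex whose simplices are the bases of the nonzero primitive totally isotropic sublattices of $M$.

\begin{lem}\label{lem:connected}
If $M\otimes\Q$ has Witt index $m\geq3$, then $\Delta(M)$ is simply connected.
\end{lem}

\begin{proof}
Call a poset \emph{$n$-spherical} if it is $n$-dimensional and $(n-1)$-connected. Let $F\colon P\to P'$ be a map of posets with $P'$ being $n$-spherical. Quillen \cite[Theorem 9.1]{Quillen} shows that $P$ is $n$-spherical if, for each $V\in P'$ of height $h$, the poset $P'_{>V}$ is $(n-h-1)$-spherical and $F^{-1}(P'_{\leq V})$ is $h$-spherical.

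Let $P$ be the poset of simplices of $\Delta(M)$, let $P'$ be the poset of nonzero totally isotropic subspaces of $M\otimes\Q$, and let $F$ take the span. By the Solomon-Tits theorem \cite{AB}, $P'$ is $(m-1)$-spherical. Applied to $V^\perp/V$, the same theorem shows that $P'_{>V}$ is $(m-\dim V-1)$-spherical. Finally, $F^{-1}(P'_{\leq V})$ is the poset of partial bases of $V\cap M$, which is $(\dim V-1)$-spherical by Maazen's theorem \cite{Maazen}. So $P$ is $(m-1)$-spherical.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{The Key Proposition}\label{sec:key}

This subsection is purely algebraic. Let $\Lambda$ be an even unimodular lattice and let $p\colon\cG\to O(\Lambda)$ be a surjective group homomorphism. We write $gv$ for $p(g)v$.

\begin{defi}
A \emph{lifting system} consists of an element $t_v\in\cG$ for each root $v$ and a subgroup $N_u\subset\cG$ for each primitive isotropic vector $u$, such that:
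\begin{enumerate}
\item $p(t_v)=r_v$, $t_v^2=1$ and $t_{-v}=t_v$;
\item $p$ maps $N_u$ isomorphically onto $\cT_u$;
\item $gt_vg^{-1}=t_{gv}$ and $gN_ug^{-1}=N_{gu}$ for all $g\in\cG$.
\end{enumerate}
For a sublattice $M\subset\Lambda$, let $R(M)$ be the subgroup generated by the $t_v$ with $v\in M$. We call $M$ \emph{good} if $p$ is injective on $R(M)$.
\end{defi}

\begin{pro}\label{pro:key}
Suppose that $\Lambda\cong3U$ or that $\Lambda\supset4U$. Then $\Lambda$ is good for every lifting system.
\end{pro}

Fix a lifting system. We will often use two consequences of (3). First, $g$ commutes with $t_v$ whenever $gv=\pm v$. In particular, $\ker p$ commutes with $R(\Lambda)$. Second, if $gu=u$ and $n\in N_u$, then the commutator of $g$ and $n$ lies in $N_u$, so it is determined by its image under $p$. Note also that goodness passes to sublattices and to images under $O(\Lambda)$.

For $u\in M$, let $N_u(M)\subset N_u$ consist of the lifts of the $T(u,x)$ with $x\in M\cap u^\perp$.

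\begin{lem}\label{lem:N}
For each root $y\in u^\perp$, we have $t_yt_{y+u}\in N_u$. If $M\cap u^\perp$ is spanned by roots, then $N_u(M)$ is generated by these elements with $y\in M\cap u^\perp$. In that case $N_u(M)\subset R(M\cap u^\perp)$ and $N_{-u}(M)=N_u(M)$.
\end{lem}

\begin{proof}
The root $y$ is primitive in the even unimodular lattice $u^\perp/\Z u$, so there is $x\in u^\perp$ with $x\cdot y=-1$. Let $n\in N_u$ lift $T(u,x)$. Then $ny=y+u$, and hence
\[
t_yt_{y+u}=(t_ynt_y^{-1})n^{-1}\in N_u .
\]
The statement on generators follows from (\ref{eq:transvection}). For the last claim, note that $t_yt_{y-u}$ is the inverse of $t_{y-u}t_y\in N_u(M)$.
\end{proof}

The proposition is proved by induction. We begin with the base case.

\begin{lem}\label{lem:base}
Every sublattice $M\subset\Lambda$ isomorphic to $3U$ is good.
\end{lem}

\begin{proof}
Identify $M$ with $\bigwedge^2\Z^4$, equipped with the wedge pairing, and write $\eps_{ij}=\eps_i\wedge\eps_j$. Then $SL_4(\Z)$ acts on $M$ with kernel $\{\pm I\}$. We let it act trivially on $M^\perp$. Let $\xi_{ij}\in O(\Lambda)$ be induced by the elementary matrix $\eps_j\mapsto\eps_j+\eps_i$. If $\{i,j,k,l\}=\{1,2,3,4\}$, then $\xi_{ij}=T(\eps_{ik},\pm\eps_{il})$. So $\xi_{ij}$ has a lift in $N_{\eps_{ik}}(M)$ for each of the two choices of $k$. Lemma \ref{lem:N} applies, since $2U$ is spanned by roots. Thus these lifts lie in $R(M)$, and $N_{\eps_{ik}}(M)=N_{\eps_{ki}}(M)$.

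\emph{Step 1: the Steinberg relations.} Let $c$ be the commutator of lifts of $\xi_{ij}$ and $\xi_{jk}$ in $R(M)$, where $\{i,j,k,l\}=\{1,2,3,4\}$. It does not depend on the lifts, and $p(c)=\xi_{ik}$. Choose the first lift in $N_{\eps_{il}}(M)$. Since $\xi_{jk}$ fixes $\eps_{il}$, we get $c\in N_{\eps_{il}}$. Now choose the second lift in $N_{\eps_{ij}}(M)$. Since $\xi_{ij}$ fixes $\eps_{ij}$, we get $c\in N_{\eps_{ij}}$. So the two lifts of $\xi_{ik}$ described above agree. Calling this common lift $x_{ik}$, we have shown that $[x_{ij},x_{jk}]=x_{ik}$.

Next let $i,j,k,l$ be any indices with $i\neq j$, $k\neq l$, $j\neq k$ and $i\neq l$. Choose $m\notin\{i,j,l\}$. Then $x_{ij}\in N_{\eps_{im}}$, and $\xi_{kl}$ fixes $\eps_{im}$. So $[x_{ij},x_{kl}]$ lies in $N_{\eps_{im}}\cap\ker p$ and is trivial.

\emph{Step 2: reduction to the group $Q$ generated by the $x_{ij}$.} This group contains $N_{\eps_{12}}(M)$ and $N_{\eps_{34}}(M)$. By Fact \ref{fact:eichler}, it acts transitively on the primitive isotropic vectors of $M$, and on the roots of $M$ of each sign. Hence $Q$ is generated by all the groups $N_u(M)$, and so it is normal in $R(M)$. Moreover,
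\[
R(M)=Q\cdot\{1,\ t_+,\ t_-,\ t_+t_-\},\qquad t_\pm=t_{\eps_{12}\pm\eps_{34}},
\]
because $t_+$ and $t_-$ are commuting involutions. These four elements map to four different components of $O(M\otimes\mathbb R)$, while $Q$ maps to the identity component. So $R(M)\cap\ker p\subset Q$.

\emph{Step 3: the remaining relations.} Put
\[
w=x_{12}x_{21}^{-1}x_{12},\qquad h=w^2,\qquad h'=(x_{34}x_{43}^{-1}x_{34})^2 .
\]
The word $hh'$ represents $-I\in SL_4(\Z)$. By Fact \ref{fact:milnor}, it suffices to show that $h^2=hh'=1$. The element $h$ acts as $-1$ on the span of $\eps_{13},\eps_{24},\eps_{14},\eps_{23}$. It therefore commutes with
\[
a=t_{\eps_{13}+\eps_{24}}\,t_{\eps_{13}-\eps_{24}}\qquad\text{and}\qquad b=t_{\eps_{14}-\eps_{23}} .
\]
Both $a$ and $b$ normalize $N_{\eps_{13}}(M)$, which contains $x_{12}$ and $x_{34}$, and $N_{\eps_{24}}(M)$, which contains $x_{21}$ and $x_{43}$. So their effect on these four elements can be computed in $O(\Lambda)$.

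The element $a$ negates $\eps_{13},\eps_{24}$ and fixes $\eps_{14},\eps_{23}$. It conjugates $x_{12}$ and $x_{21}$ to their inverses, and hence $w$ to $w^{-1}$. Thus $h=h^{-1}$. The element $b$ exchanges $\eps_{14},\eps_{23}$ and fixes $\eps_{13},\eps_{24}$. It conjugates $x_{12}$ to $x_{34}$ and $x_{21}$ to $x_{43}$. Thus $h=h'$.
\end{proof}

We now set up the induction. After changing the sign of the form if necessary, write $\Lambda=U_1\oplus\dots\oplus U_g\oplus K$, where $K$ is a sum of negative definite $E_8$ lattices. Adding one simple root at a time, we build each copy of $E_8$ through the chain
\[
A_1\subset A_2\subset A_3\subset A_4\subset D_5\subset E_6\subset E_7\subset E_8 .
\]
This gives primitive sublattices $0=K_0\subset K_1\subset\dots\subset K$, with $K_i$ of rank $i$. Put
\[
M_{m,i}=U_1\oplus\dots\oplus U_m\oplus K_i .
\]
For $m\geq2$ this lattice is spanned by roots.

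Every primitive isotropic $u\in M=M_{m,i}$ satisfies $u\cdot M=\Z$. Indeed, if $u\cdot M=d\Z$, then $M+\Z\frac ud$ is an even lattice containing $M$ with index $d$. So $d^2$ divides $|\det M|\leq5$. If $d=2$, we obtain an even unimodular lattice of signature $-i$ with $i\equiv3$ or $5\pmod 8$, which is impossible.

\begin{lem}\label{lem:stability}
Let $4\leq m\leq g$. If $M_{m-1,i}$ is good, then so is $M_{m,i}$.
\end{lem}

\begin{proof}
Write $M=M_{m,i}=U_1\oplus M'=U_1\oplus U_2\oplus M''$. The lattice $M'$ is good, since a permutation of the planes carries it to $M_{m-1,i}$. Put $G=G(M)$, $R=R(M)$ and $Z=R\cap\ker p$. By Fact \ref{fact:kneser}, $R$ is a central extension of $G$ by $Z$. For a vertex $u$ of $\Delta=\Delta(M)$, let $G_u$ be its stabilizer and let $P_u=R(M\cap u^\perp)$. Then $gP_ug^{-1}=P_{gu}$ for $g\in R$.

\emph{Step 1: $G$ is transitive on ordered simplices of $\Delta$ of dimension $0$, $1$ and $2$.} Take an ordered simplex $(u_1,u_2,u_3)$. The shorter cases are the same. Each of $M,M',M''$ contains $2U$, so we can apply Fact \ref{fact:eichler} to them in turn. This moves $u_1$ to $e_1$, then $u_2$ into $e_2+\Z e_1$, and then $u_3$ into $e_3+\Z e_1+\Z e_2$. We finish with an element of $GL_3(\Z)$, acting on $\langle e_1,e_2,e_3\rangle$ and dually on $\langle f_1,f_2,f_3\rangle$.

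\emph{Step 2: $p\colon P_u\to G_u$ is an isomorphism.} We may take $u=e_1$. The transvections $T(e_1,x)$ with $x\in M'$ act simply transitively on the isotropic $f\in M$ with $e_1\cdot f=1$. So $G_{e_1}$ is the semidirect product of this group of transvections with $G(M')$. The roots in $M\cap e_1^\perp$ are the vectors $y+ne_1$ with $y$ a root of $M'$ and $n\in\Z$. Hence Lemma \ref{lem:N} gives $P_{e_1}=N_{e_1}(M)\cdot R(M')$. The first factor maps isomorphically onto the group of transvections. The second maps isomorphically onto $G(M')$, by goodness and Fact \ref{fact:kneser}.

\emph{Step 3: if $\{u,u'\}$ is an edge, then every element of $P_u$ that fixes $u'$ lies in $P_{u'}$.} We may take $(u,u')=(e_1,e_2)$. By Step 2, it suffices to show that $P_{e_1}\cap P_{e_2}$ maps onto $G_{e_1}\cap G_{e_2}$. Apply the description of stabilizers in Step 2 to $M$ and then to $M'$. It shows that $G_{e_1}\cap G_{e_2}$ is generated by $G(M'')$, by $T(e_1,e_2)$, and by the $T(e_1,y)$ and $T(e_2,y)$ with $y$ a root of $M''$. We can omit $T(e_1,e_2)$, because $T(e_2,f_3)$ conjugates $T(e_1,e_3)$ to $T(e_1,e_3-e_2)$.

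For $j=1,2$, the element $t_yt_{y+e_j}\in P_{e_1}\cap P_{e_2}$ lifts $T(e_j,\pm y)$. Now let $k\in P_{e_1}$ lift an element of $G(M'')$. Put $z=f_1+f_2$ and $\sigma=t_{e_2-z}t_{e_1-z}$, so that $\sigma e_1=e_2$. Since $k$ fixes the roots $e_1-z$ and $e_2-z$, it commutes with $\sigma$. Hence $k=\sigma k\sigma^{-1}\in P_{e_2}$.

\emph{Step 4: a covering of the 2-skeleton $\Delta^{(2)}$.} Let $\Omega=R/P_{e_1}$, with base point $\omega_1$. Map it to the vertices of $\Delta$ by $g\omega_1\mapsto ge_1$. By Step 2, $Z$ acts simply transitively on each fiber, and each point over $u$ has stabilizer $P_u$.

The group permuting $U_1,U_2,U_3$ fixes $e_4$, so it lifts isomorphically to a subgroup $\Sigma\subset P_{e_4}$. By Step 3, the stabilizer of $e_1$ in $\Sigma$ lies in $P_{e_1}$. So the orbit $\Sigma\omega_1$ consists of three points $\omega_1,\omega_2,\omega_3$ over $e_1,e_2,e_3$, and $\Sigma$ permutes them in all possible ways. Let $\widetilde\Delta$ be the complex with vertex set $\Omega$ whose simplices are the $R$-translates of the faces of $\{\omega_1,\omega_2,\omega_3\}$. Every ordered simplex of $\widetilde\Delta$ has the form $g(\omega_1,\dots,\omega_j)$ with $g\in R$.

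We claim that each ordered simplex of $\Delta^{(2)}$ has a unique lift with a prescribed first vertex. Existence follows from Step 1 and the action of $Z$. For uniqueness, suppose that $g(\omega_1,\dots,\omega_j)$ and $g'(\omega_1,\dots,\omega_j)$ are two such lifts. Then $g^{-1}g'$ lies in $P_{e_1}$ and fixes $e_1,\dots,e_j$. By Step 3 it lies in $P_{e_1}\cap\dots\cap P_{e_j}$, so it fixes $\omega_1,\dots,\omega_j$. This proves the claim, and so $\widetilde\Delta\to\Delta^{(2)}$ is a covering.

\emph{Step 5: conclusion.} By Lemma \ref{lem:connected} the covering is trivial. So $Z$ acts freely on its set of components, and each component has a vertex over every $u$. A root $v\in M$ is orthogonal to some primitive $u\in\langle e_1,e_2\rangle$. Then $t_v\in P_u$ fixes all the vertices over $u$, so it preserves each component. The $t_v$ generate $R$, which contains $Z$. Hence $Z$ is trivial.
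\end{proof}

\begin{lem}\label{lem:exchange}
If $M_{g,i-1}$ is good, then so is $M_{g-1,i}$.
\end{lem}

\begin{proof}
Write $K_i=K_{i-1}\oplus\Z d$ as a group, and let $\lambda\colon K_i\to\Z$ be the coefficient of $d$. Since $K_i$ is primitive in the unimodular lattice $K$, there is $c\in K$ with $c\cdot y=-\lambda(y)$ for all $y\in K_i$. For such $y$, we have
\[
T(f_1,-d)\,T(e_1,c)\,y=T(f_1,-d)\big(y+\lambda(y)e_1\big)\in y-\lambda(y)d+U_1\subset U_1\oplus K_{i-1}.
\]
Both transvections fix $U_2,\dots,U_g$. So their product carries $U_2\oplus\dots\oplus U_g\oplus K_i$ into $M_{g,i-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:key}]
The case $\Lambda\cong3U$ is Lemma \ref{lem:base}, so let $g\geq4$. Lemmas \ref{lem:base} and \ref{lem:stability} show that $M_{g,0}$ is good. If $M_{g,i-1}$ is good, then $M_{g-1,i}$ is good by Lemma \ref{lem:exchange}, and then $M_{g,i}$ is good by Lemma \ref{lem:stability}. Induction on $i$ reaches $\Lambda$.
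\end{proof}

\subsection{A Lifting System from Two Stabilizations}\label{sec:lifts}

Let $Y$ be a closed simply connected spin 4-manifold, and let $e\subset Y^\circ$ be a sphere of square zero with a dual $f$. A regular neighborhood $W$ of $e\cup f$ is a punctured $\sxs$. Surgery on $e$ replaces $W$ by a ball $B$ and produces a simply connected spin manifold $\bar Y$. A diffeomorphism $k$ of $Y^\circ$ that is the identity near $e$ and near the boundary induces a class $\bar k\in\Gamma(\bar Y)$. Let $N(Y,e)\subset\Gamma(Y)$ be the subgroup of classes represented by such $k$ with $\bar k=1$. It is normalized by every diffeomorphism that is the identity near $e$ and near the boundary.

\begin{lem}\label{lem:transvection}
The action on homology maps $N(Y,e)$ isomorphically onto $\cT_{[e]}$.
\end{lem}

\begin{proof}
An element $k$ as above fixes $[e]$ and acts on $[e]^\perp/\Z[e]=H_2(\bar Y)$ as $\bar k$ does. So $N(Y,e)$ maps to $\cT_{[e]}$.

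Surjectivity is Wall's construction \cite{Wall}. Drag the surgery circle in $\bar Y^\circ$ around a loop that sweeps out a given class $x\in H_2(\bar Y)$. Its framing returns unchanged because $\bar Y$ is spin. The end of the ambient isotopy therefore defines a diffeomorphism $k$ of $Y^\circ$ with $\bar k=1$, and this induces $T([e],\pm x)$.

For injectivity, suppose that $\bar k=1$ and that $k$ acts trivially on homology. The spheres $f$ and $k(f)$ are homologous, have the common dual $e$, and coincide near $e$. By Fact \ref{fact:gabai}, we can arrange $k(f)=f$ by an isotopy supported away from $e$. A diffeomorphism of a 2-disk fixing its boundary is isotopic to the identity relative to the boundary, and $\pi_2(SO(2))=0$. So a further isotopy, still supported away from $e$, makes $k$ the identity near $f$. After shrinking $W$, we may assume that $k$ is the identity on $W$.

Now $\bar k$ is the identity on $B$, and it is still trivial in $\Gamma(\bar Y)$. By Fact \ref{fact:delta}(2), $k$ is isotopic to the identity or to the twist along $\partial W$. The latter is $\delta_{\sxs}$, which is trivial.
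\end{proof}

\begin{lem}\label{lem:twists}
Let $X$ be a closed simply connected spin 4-manifold. If $S,S'\subset X^\circ$ are spheres of square $\pm2$ with $[S]=\pm[S']$, then $\tau_S^+=\tau_{S'}^+$ in $\Gamma(X_1)$.
\end{lem}

\begin{proof}
Orient the spheres so that $[S]=[S']$. Let $Y=X_1$, and let $e,f$ be the two factor spheres of the new summand. Let $e'$ be a parallel copy of $e$ on the boundary of a thin tubular neighborhood of $e$. Tube $S$ to $e'$ along an arc whose interior misses $S$, $f$ and this neighborhood. The result is a sphere $\hat S$ in the class $[S]+[e]$. It has the same square as $S$, is disjoint from $e$, and has $f$ as a dual.

After surgery on $e$, the sphere $e'$ bounds a 3-ball disjoint from $S$ and from the interior of the arc. So $\hat S$ and $S$ are isotopic in $\bar Y^\circ$, and therefore
\[
\tau_{\hat S}\,(\tau_S^+)^{-1}\in N(Y,e).
\]
Construct $\hat S'$ from $S'$ in the same way. The two resulting elements of $N(Y,e)$ have the same action on homology, so they are equal by Lemma \ref{lem:transvection}. The spheres $\hat S$ and $\hat S'$ are homologous and have the common dual $f$, so $\tau_{\hat S}=\tau_{\hat S'}$ by Fact \ref{fact:gabai}. Hence $\tau_S^+=\tau_{S'}^+$.
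\end{proof}

\begin{pro}\label{pro:system}
Let $X$ be a closed simply connected spin 4-manifold with indefinite intersection form. Put $\Lambda=H_2(X_1)$, and let $\cG$ be the image of $\Gamma(X_1)$ in $\Gamma(X_2)$. Then the action $p\colon\cG\to O(\Lambda)$ is surjective. It has a lifting system with $t_{[S]}=\tau_S^+$ for every sphere $S\subset X_1^\circ$ of square $\pm2$.
\end{pro}

\begin{proof}
Surjectivity is Fact \ref{fact:wall}. Let $e,f\subset X_1^\circ$ be the factor spheres of the summand $\sxs$. Since $\Lambda\supset2U$, Facts \ref{fact:wall} and \ref{fact:eichler} show that $\Gamma(X_1)$ is transitive on the primitive vectors of each square. The classes $[e]\pm[f]$ are represented by spheres, so every root $v$ is represented by a sphere $S\subset X_1^\circ$. Put $t_v=\tau_S^+$. This is well defined by Lemma \ref{lem:twists}, applied to $X_1$. Fact \ref{fact:tau} gives the required properties of the $t_v$.

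Let $N=N(X_1,e)^+$. Surgery on $e$ commutes with stabilization, so $N\subset N(X_2,e)$. By Lemma \ref{lem:transvection}, $N$ consists exactly of the elements of $N(X_2,e)$ that induce $T([e],x)$ for some $x\in\Lambda\cap[e]^\perp$. In particular, $p$ maps $N$ isomorphically onto $\cT_{[e]}$.

We claim that $\varphi^+$ normalizes $N$ whenever $\varphi\in\Gamma(X_1)$ fixes the class $[e]$. The spheres $e$ and $\varphi(e)$ have duals, so they are non-characteristic and have simply connected complements. By Fact \ref{fact:akmrs}, they are isotopic in $X_2^\circ$. The group of orientation preserving diffeomorphisms of $S^2$ is connected and $\pi_2(SO(2))=0$. So $\varphi^+$ is isotopic to a diffeomorphism that is the identity near $e$, and it normalizes $N(X_2,e)$. Since $\varphi^+$ preserves $\Lambda\cap[e]^\perp$, it also normalizes $N$.

For a primitive isotropic $u$, choose $g\in\cG$ with $g[e]=u$ and put $N_u=gNg^{-1}$. By the claim, this does not depend on $g$. The required properties of the $N_u$ follow.
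\end{proof}

\subsection{Proof of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm:products}]
We may assume that $b_2(X)>0$ and that the spheres lie in $X^\circ$. By Donaldson's theorems \cite{Don1,Don2}, the form of $X$ is $U$ or $2U$, or else $b^+(X),b^-(X)\geq3$. So Proposition \ref{pro:system} applies, and
\[
(\tau_{S_1}\cdots\tau_{S_r})^{++}=t_{[S_1]}\cdots t_{[S_r]}\in R(H_2(X))\cap\ker p .
\]
If the form is $U$, with basis $e_1,f_1$, then $R(H_2(X))$ is generated by the commuting involutions $t_{e_1\pm f_1}$, and $p$ is injective on it. In the other cases $\Lambda\cong3U$ or $\Lambda\supset4U$, and Proposition \ref{pro:key} applies. So the product is trivial in $\Gamma(X_2)$.
\end{proof}

The next lemma is the four-dimensional analogue of the familiar monodromy relation for a pencil of curves.

\begin{lem}\label{lem:pencil}
Let $X$ be a simply connected smooth hyperplane section of a smooth projective threefold $V$. Then $\delta_X\in\Gamma(X)$ is a product of Dehn twists along spheres of square $-2$.
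\end{lem}

\begin{proof}
All smooth hyperplane sections of $V$ are diffeomorphic, so we may assume that $X$ belongs to a Lefschetz pencil (see \cite{Lamotke}). Its base locus $C$ is a nonempty smooth curve. Blowing up $C$ gives a Lefschetz fibration over $\mathbb{CP}^1$ with fiber $X$ and exceptional divisor $C\times\mathbb{CP}^1$. A point $c\in C$ gives a section $\{c\}\times\mathbb{CP}^1$ that avoids the critical points. As a smooth bundle, its normal bundle is $T_cC\oplus\mathcal O(-1)$, which has $w_2\neq0$.

Write $\mathbb{CP}^1$ as a union of two disks $D$ and $D'$, with all critical values in the interior of $D$. Trivialize the normal bundle of the section over $D$, and remove a tubular neighborhood of the section. The monodromy along $\partial D$ is then an element of $\Gamma(X)$. By Picard-Lefschetz theory, it is the product of the Dehn twists along the vanishing spheres, which have square $-2$.

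Over $D'$ the fibration is a trivial bundle. So the monodromy would be trivial if we used a trivialization of the normal bundle that extends over $D'$. The two trivializations differ along $\partial D$ by a loop in $SO(4)$, and this loop is essential because $w_2\neq0$. Hence the monodromy is $\delta_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A quartic surface is a hyperplane section of $\mathbb{CP}^3$ in its Veronese embedding of degree four. By Lemma \ref{lem:pencil}, $\delta_{K3}$ is a product of twists along spheres of square $-2$, and it acts trivially on homology. Theorem \ref{thm:products} gives $\delta_{K3}^{++}=1$. Extending the isotopy by the identity over the second $K3$ summand, and over any further copies of $\sxs$, proves the case $n\geq2$. For $n\leq1$ the twist is nontrivial by \cite{KM} and \cite[Theorem 1.2]{Lin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
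We start with an observation. Suppose a manifold is a connected sum of at least two copies of $\sxs$ and of manifolds $Y$ with $\delta_Y^{++}=1$. Then its boundary twist is trivial. Indeed, by Fact \ref{fact:delta}(3) this twist is the product of the $\delta_Y$, and each $\delta_Y$ is trivial in an embedded copy of $Y_2^\circ$.

Since $\delta_X^{++}=\delta_{X_2}$, it therefore suffices to prove $\delta_Y^{++}=1$ for each summand $Y$ of $X$. This condition does not depend on the orientation. If $Y$ is not spin, then $\delta_Y=1$. If $Y$ is a spin hyperplane section, we apply Lemma \ref{lem:pencil} and Theorem \ref{thm:products}.

Finally, let $Y$ be a spin elliptic surface. It has signature $-16k$ and $b^+=4k-1$ for some $k\geq1$. Gompf \cite{Gompf} proved that simply connected elliptic surfaces dissolve after one stabilization, which here means that
\begin{equation}\label{eq:gompf}
Y_1\cong k\,K3\ \#\ k(\sxs).
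\end{equation}
The observation now gives $\delta_Y^{++}=\delta_{Y_2}=1$. If $k\geq2$, it even gives $\delta_Y^+=\delta_{Y_1}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
Suppose that one of the surfaces, say $X$, is not a homotopy $K3$. Then either it is not spin, or $k\geq2$ in (\ref{eq:gompf}). In both cases $\delta_X^+=1$ by the previous proof, so the neck twist is trivial after one stabilization.

Now suppose that both are homotopy $K3$ surfaces. By (\ref{eq:gompf}), both $X_1$ and $X_1'$ are diffeomorphic to $K3\#(\sxs)$. By Fact \ref{fact:delta}(3), the summand $\sxs$ can be moved across the neck without changing the twist. So the diffeomorphisms
\[
X_1\#X'\ \cong\ K3\#(\sxs)\#X'\ \cong\ K3\#X_1'\ \cong\ K3\#K3\#(\sxs)
\]
identify the stabilized neck twist with the stabilization of $\delta$. The latter is nontrivial by \cite[Theorem 1.2]{Lin}.
\end{proof}

\subsection{A Second Proof of Theorem \ref{thm:main}}\label{sec:second}

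We prove $\delta_{K3}^{++}=1$ again, this time without Proposition \ref{pro:key}. Realize $X=K3$ as a double plane $w^2=F$, where $F$ is a real sextic form defining a smooth curve with a real point $q$. Let $\alpha$ be complex conjugation and let $\beta$ be the involution $w\mapsto-w$. These maps commute and fix $q$. In suitable coordinates at $q$, they are
\[
\alpha(z_1,z_2)=(\bar z_1,\bar z_2),\qquad \beta(z_1,z_2)=(z_1,-z_2).
\]
Choose paths $A_s$ and $B_s$ in $SO(4)$ from the identity to these two linear maps. Use them in a spherical shell around $q$ to make $\alpha$ and $\beta$ the identity near $q$, and so obtain classes $a,b\in\Gamma(X)$. The commutator $[a,b]$ is the twist along the loop $[A_s,B_s]$. This loop is essential, because the lifts of the two linear maps to $\mathrm{Spin}(4)$ anticommute. Thus $[a,b]=\delta_X$, as in \cite{BK,Lindblad}.

The map $\beta$ is the monodromy of the loop $e^{i\theta}F$ in the space of sextic forms defining smooth curves. The fundamental group of this space is generated by meridians of the discriminant, whose monodromies are twists along spheres of square $-2$. So $b$ is a product of such twists and a power of $\delta_X$. Let $h\in H_2(X)$ be the class of the preimage of a line. Then $h^2=2$, $a_*h=-h$ and $b_*=-r_h$.

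Now pass to the group $\cG$ of Proposition \ref{pro:system}, keeping the names $a$, $b$ and $\delta_X$ for their images. The element $\delta_X$ is central in $\cG$ by Fact \ref{fact:delta}. Let $e,f\in\Lambda$ be the classes of the factor spheres of $\sxs\subset X_1$, and put
\[
\iota=b\,t_h\,t_{e+f}\,t_{e-f}.
\]
Since $p(\iota)=-1$, the element $\iota$ commutes with every $t_v$. Since $\iota$ is a product of elements $t_v$ and a power of $\delta_X$, it commutes with $\ker p$. By Fact \ref{fact:kneser}, the $t_v$ and $\ker p$ generate $\cG$, so $\iota$ is central. The element $a$ preserves each of $h$, $e+f$ and $e-f$ up to sign, so it commutes with $t_h\,t_{e+f}\,t_{e-f}$. Hence $a$ commutes with $b$, and $\delta_X=[a,b]$ is trivial in $\Gamma(X_2)$. \qed

\end{document}
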